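\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\bbC{\mathbb{C}}\def\bbF{\mathbb{F}}\def\bbP{\mathbb{P}}
\def\bbQ{\mathbb{Q}}\def\bbZ{\mathbb{Z}}
\def\calE{\mathcal{E}}\def\calF{\mathcal{F}}\def\calG{\mathcal{G}}
\def\calI{\mathcal{I}}\def\calK{\mathcal{K}}\def\calL{\mathcal{L}}
\def\calM{\mathcal{M}}\def\calN{\mathcal{N}}\def\calO{\mathcal{O}}
\def\J{\mathcal{J}}\def\cJ{\check{\mathcal{J}}}
\def\GH{\mathrm{GH}}\def\HT{\mathrm{HT}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Aut}{Aut}
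\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cl}{cl}

\title{Non-vanishing of the $p$-adic Jacquet--Langlands transfer from a division algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a $p$-adic field and $D$ the central division algebra of invariant $1/n$ over $F$. The compactly supported cohomology of Drinfeld's space transfers mod $p$ and $p$-adic representations of $D^\times$ to $\GL_n(F)$. We prove that this transfer kills no non-zero unitary Banach representation and, for odd $p$, no non-zero smooth mod $p$ representation. There is no condition on $n$ or $F$, and no admissibility or genericity hypothesis. A representation is recovered from its transfer by means of the Euler class of a $v$-vector bundle on the Brauer--Severi variety of $D$. The Tate twist contributes a non-zero Brauer class to the Euler class. Using it, we also show that Scholze's functor for $\GL_2(F)$ kills no non-zero unitary Banach representation, and no non-zero smooth mod $p$ representation when $p\nmid[F:\bbQ_p]$.
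\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Fix a prime $p$, a finite extension $F/\bbQ_p$ and an integer $n\ge 2$. Put $G=\GL_n(F)$, and let $D$ be the central division algebra over $F$ of invariant $1/n$. The classical Jacquet--Langlands correspondence attaches a discrete series representation of $G$ to every irreducible smooth complex representation of $D^\times$. With mod $p$ or $p$-adic coefficients, the transfer is defined geometrically. The Lubin--Tate space of infinite level is a $G$-torsor over $\bbP^{n-1}$ and a $D^\times$-torsor over Drinfeld's space $\Omega$. Smooth representations $\pi$ of $G$ and $\tau$ of $D^\times$ on $\bbZ/p^m$-modules therefore define equivariant \'etale sheaves $\calF_\pi$ on $\bbP^{n-1}$ and $\calF_\tau$ on $\Omega$. Their cohomology gives functors in both directions.

The first is Scholze's functor \cite{Sch18},
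\[
\J(\pi):=R\Gamma(\bbP^{n-1}_{\bbC_p},\calF_\pi).
\]
The second goes in the direction of the classical correspondence. It comes in two versions,
\[
\cJ_C(\tau):=R\Gamma_c(\Omega_C,\calF_\tau),\qquad
\cJ^+(\tau):=R\Gamma_c(\Omega_{\bbC_p},\calF_\tau\otimes_{\bbZ_p}\calO^+),
\]
where $C$ is a complete algebraically closed extension of $\bbC_p$. For Scholze's functor and admissible $\pi$, the two analogous versions agree up to almost isomorphism after extending scalars \cite{Sch18}. As $\Omega$ is not proper, we have to distinguish them: $\cJ^+$ almost commutes with extension of the base field, whereas $\cJ_C$ may grow with $C$. For a unitary Banach representation $B$ with unit ball $B^\circ$, and for $\Phi$ any of these functors, put
\[
\Phi(B):=\bigl(R\varprojlim\nolimits_m\Phi(B^\circ/p^m)\bigr)[1/p].
\]

A basic problem about these functors is to decide when they vanish. For $\J$ and $G=\GL_2(\bbQ_p)$, non-vanishing results were obtained by global methods in \cite{CK,Pas,DPS,HW}. In general, Hansen and Mann \cite{HM} prove a lower bound for the size of $\J(\pi)$ which is conditional on $\J(\pi)\neq0$, and they leave non-vanishing as a conjecture already for principal series of $\GL_2(F)$. In the other direction, the transfer of the trivial representation is computed in \cite{CDHN,PY}. For $\GL_2(\bbQ_p)$, the cohomology of the finite layers of the Drinfeld tower, which concerns finite-dimensional $\tau$, is studied in \cite{CDN20,CDN23}. The representations of $D^\times$ that occur in completed cohomology are typically infinite-dimensional, and we know of no general non-vanishing result for such representations.

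This paper solves the non-vanishing problem for the transfer from $D^\times$ to $G$, apart from one family of mod $2$ cases. Set
\[
\nu:=\begin{cases}2&\text{if $p=2$, $n\equiv2\pmod 4$ and $[F:\bbQ_2]$ is odd},\\ 1&\text{otherwise.}\end{cases}
\]
Call $C$ \emph{large} if the completed residue field of every point of the adic space $\bbP^{n-1}_F$ embeds into $C$ over $F$. Such fields exist, since any set of complete extensions of $F$ has a common complete extension.

\begin{theorem}[Theorems \ref{thm:smooth}, \ref{thm:Oplus} and \ref{thm:banach}]\label{thm:main}
Let $C$ be large.
\begin{enumerate}[(1)]
\item Assume $\nu=1$, which holds for every odd $p$. If $\tau$ is a non-zero smooth mod $p$ representation of $D^\times$, then $\cJ^+(\tau)$ is not almost zero and $\cJ_C(\tau)\ne0$. The same holds for every bounded complex of such representations which is not acyclic.
\item For all $p$, $n$ and $F$, and every non-zero unitary Banach representation $B$ of $D^\times$, we have $\cJ^+(B)\neq0$ and $\cJ_C(B)\ne0$.
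\item Let $t$ be an endomorphism of a smooth representation $\tau$ of $D^\times$ on a $\bbZ/p^m$-module. If $t$ acts by zero on $H^i_c(\Omega_C,\calF_\tau)$ for $0\le i\le 2n-2$, then $\nu\, t^{2n-1}=0$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item Suppose $\nu=1$. By (1), a morphism of mod $p$ representations is an isomorphism as soon as its transfer is one. By (3), if a commutative ring acts on $\tau$ (for instance a Hecke algebra), then the annihilators of $\tau$ and of $H^*_c(\Omega_C,\calF_\tau)$ have the same radical.
\item A smooth representation of $\calO_D^\times$ is the union of its finite subrepresentations. This does not reduce (1) to finite-dimensional $\tau$, because cohomology classes can die in the colimit. Likewise (2) is not a formal consequence of (1), because the integral cohomology could be torsion.
\end{enumerate}
\end{remark}

For $n=2$ the method also applies to Scholze's functor, again without admissibility.

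\begin{theorem}[Theorem \ref{thm:GL2}]\label{thm:GL2intro}
Let $n=2$. Then $\J(B)\neq0$ for every non-zero unitary Banach representation $B$ of $\GL_2(F)$. If $p\nmid[F:\bbQ_p]$, then $\J(\pi)\ne0$ for every non-zero smooth mod $p$ representation $\pi$ of $\GL_2(F)$.
\end{theorem}

The proofs are local, and compute none of the cohomology groups in question. Put $d=n-1$. Over $F$, the target of the Gross--Hopkins period map is a Brauer--Severi variety $X$. Twisting $\bbP^{d}\supset\Omega$ by the Lubin--Tate torsor gives a fibration $q:Y\to X$ in projective spaces. It carries a sheaf $\calG_\tau$ whose cohomology along the fibres is the transfer of $\tau$. The Hodge--Tate period map is a section of $q$, and $\calG_\tau$ is \emph{constant} along this section, with value $\tau$. The Gysin map of the section, followed by restriction to the section, gives
\begin{equation}\label{eq:intro}
\tau\longrightarrow H^{2d}(Y,\calG_\tau(d))\longrightarrow H^{2d}(X,\tau(d)).
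\end{equation}
The composite is multiplication by the Euler class $e$ of the normal bundle, which is independent of $\tau$. The normal bundle is the $v$-vector bundle $T_X^\vee\otimes\widehat\calO(-1)$, and the following computation shows that $e$ is almost always indivisible.

\begin{proposition}[Propositions \ref{prop:kappa} and \ref{prop:euler}]\label{prop:intro}
The first Chern class $\kappa\in H^2(F,\bbZ_p(1))\cong\bbZ_p$ of $\widehat\calO(1)$ is $[F:\bbQ_p]$ times a unit. We have
\[
e=(-1)^d\bigl(c_d(T_X)+\kappa\, c_{d-1}(T_X)\bigr),
\]
and there is a linear form on $H^{2d}(X,\bbZ/p^m(d))$ which takes the value $\nu$ on $e$.
\end{proposition}

When $p\nmid n$ the geometric degree is such a linear form, up to a unit. When $p\mid n$ we use the Brauer class of $D$. For Theorem \ref{thm:GL2intro} we exchange the two towers and replace $X$ by a single closed point of $\Omega$. The Euler class is then $-\kappa$. This class is zero with $\ell$-adic coefficients, $\ell\neq p$, in agreement with the fact that irreducible principal series have no classical transfer.

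\begin{remark}
\begin{enumerate}[(i)]
\item The maps in (\ref{eq:intro}) are modelled on the creation and annihilation operators of V.~Lafforgue \cite{Laf} and Fargues--Scholze \cite{FS}. Splitting a map by an Euler class goes back to Becker--Gottlieb \cite{BG}. Chern classes of bundles on perfectoid spaces are used in \cite{EH}, and a relation between first Chern classes and local class field theory appears in \cite{Far20}.
\item We do not prove that Scholze's functor is non-zero in general for $n\geq3$. The Euler class at a closed point of $\Omega$ is then $\pm\kappa^{n-1}=0$. We also leave open part (1) of Theorem \ref{thm:main} when $\nu=2$, and whether one may take $C=\bbC_p$ in the statements about $\cJ_C$.
\end{enumerate}
\end{remark}

\subsection*{Overview}
In \S\ref{sec:towers} we recall the two towers, compare their tangent bundles and descend them to $F$. The retraction formula behind (\ref{eq:intro}) is proved in \S\ref{sec:retraction}, and the Euler class is computed in \S\ref{sec:kappa} and \S\ref{sec:euler}. Section \ref{sec:applications} contains the proofs of Theorems \ref{thm:main} and \ref{thm:GL2intro}. The usual base change and purity theorems for diamonds exclude $p$-torsion coefficients, so Appendix \ref{sec:appendix} establishes the few facts that we use in their place.

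\subsection*{Notation and conventions}
We write $\varpi$ for a uniformizer of $F$, $k_F$ for the residue field, and $F_n\subset\bbC_p$ for the unramified extension of degree $n$. Throughout, $d=n-1$ and $\Lambda=\bbZ/p^m$. A mod $p$ representation is a representation on an $\bbF_p$-vector space. A unitary Banach representation is a $\bbQ_p$-Banach space with a continuous action that preserves the norm. Larger coefficient fields are included by restriction of scalars.

We use the language of diamonds \cite{ECD}, and we write a proper $F$-scheme and its diamond with the same letter. This does not change the cohomology of torsion sheaves coming from the scheme, by \cite[Theorem 3.7.2]{Hub} and \cite[Lemma 15.6]{ECD}. The completed structure sheaf is $\widehat\calO$, and $(i)$ denotes a Tate twist. An \'etale sheaf is \emph{overconvergent} if its pullback to every geometric point $\Spa(C,C^+)$ is constant. The space $\Omega\subset\bbP^d_F$ parametrizes the lines which lie in no $F$-rational hyperplane. With $j$ the inclusion, $R\Gamma_c(\Omega_C,-)=R\Gamma(\bbP^d_C,j_!-)$. For $K/\bbQ_p$ finite, $\inv_K:H^2(K,\bbZ_p(1))\xrightarrow{\sim}\bbZ_p$ is the invariant map.

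\section{Euler classes on the two towers}

\subsection{The two towers}\label{sec:towers}

\subsubsection{Period maps}
For a perfectoid space $Z$ over $k_F$, let $\mathrm{FF}_Z$ be the relative Fargues--Fontaine curve attached to $F$ \cite[Chapter II]{FS}. An untilt $Z^\sharp$ over $F$ is a Cartier divisor on $\mathrm{FF}_Z$. Its ideal $\calI$ satisfies
\[
\calI/\calI^2=\mathrm{gr}^1\mathbb{B}^+_{\mathrm{dR}}=\calO_{Z^\sharp}(1).
\]
Choose $b\in\GL_n(F)$ with $b^n=\varpi^{-1}$. The isocrystal $(F^n,b)$ defines the vector bundle $\calE=\calO(1/n)$, together with a trivialization $\calE|_{Z^\sharp}=\calO_{Z^\sharp}^n$. Let $\sigma$ be the Frobenius of $F_n/F$. If $Z^\sharp$ lies over $F_n$, then $\calE$ has an action of
\[
D=\{\delta\in M_n(F_n):\delta b=b\,\sigma(\delta)\}.
\]

Let $\calM_\infty\to\Spd F$ be the moduli space of injections $\alpha:\calO^n\hookrightarrow\calE$ whose cokernel is a line bundle $L$ on $Z^\sharp$. The group $G$ acts through the source. Over $F_n$, the group $D^\times$ acts through the target. The element $\varpi\in G$ acts as $\varpi^{-1}\in D^\times$. Restricting $\alpha$ to $Z^\sharp$ gives an exact sequence of vector bundles
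\begin{equation}\label{eq:four}
0\to L(1)\to\calO_{Z^\sharp}^n\xrightarrow{\ \alpha\ }\calE|_{Z^\sharp}\to L\to0,
\end{equation}
because $\mathrm{Tor}_1(L,\calO_{Z^\sharp})=L\otimes\calI/\calI^2$. The line on the left and the quotient on the right define maps $\pi_{\HT}$ and $\pi_{\GH}$ from $\calM_\infty$ to projective spaces. The next theorem is due to Drinfeld, Gross--Hopkins \cite{GH}, Faltings and Fargues. For this form of it, see \cite[\S6.3, \S7]{SW13} and \cite[Lectures 23 and 24]{SW20}.

\begin{theorem}\label{thm:towers}
The diamond $\calM_{\infty,\bbC_p}$ is the Lubin--Tate space, and also the Drinfeld space, of infinite level. The map $\pi_{\GH}:\calM_\infty\to\bbP^d_F$ is a pro-\'etale $G$-torsor. The map $\pi_{\HT}$ has image $\Omega$, and $\calM_{\infty,F_n}\to\Omega_{F_n}$ is a pro-\'etale $D^\times$-torsor.
\end{theorem}

\subsubsection{Descent to $F$}
Put $\bar G=G/\varpi^{\bbZ}$ and $\bar D^\times=D^\times/\varpi^{\bbZ}$. We need a model over $F$ on which both groups act. It is given by the usual Weil descent datum.

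\begin{proposition}\label{prop:descent}
There is a diamond $\calM$ over $F$ with an action of $\bar G\times\bar D^\times$ and an equivariant isomorphism $\calM_{F_n}\cong\calM_{\infty,F_n}/\varpi^\bbZ$, such that:
\begin{enumerate}[(i)]
\item $\pi_{\HT}$ descends to a $\bar G$-equivariant $\bar D^\times$-torsor $\calM\to\Omega$;
\item $\pi_{\GH}$ descends to a $\bar D^\times$-equivariant $\bar G$-torsor $\calM\to X$, where $X$ is a Brauer--Severi variety of dimension $d$ whose class in $\mathrm{Br}(F)$ has order $n$, and $\bar D^\times$ acts through $\Aut(X)(F)$;
\item there is a $\bar G\times\bar D^\times$-equivariant isomorphism of $v$-vector bundles on $\calM$
\begin{equation}\label{eq:tangent}
\pi_{\HT}^*T_\Omega\cong(\pi_{\GH}^*T_X)^\vee\otimes\widehat\calO(-1).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
The action of $\sigma$ on $\calM_{\infty,F_n}$ commutes with $G$ and with $b\in D^\times$. It normalizes $D^\times$, on which it induces conjugation by $b$ or by $b^{-1}$. Hence, for a suitable sign, $\sigma'=b^{\pm1}\sigma$ commutes with $G\times D^\times$. Its $n$-th power is $\varpi^{\mp1}$, so $\sigma'$ is a Galois descent datum on $\calM_{\infty,F_n}/\varpi^\bbZ$. Let $\calM$ be the descended diamond.

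Since $D^\times$ acts trivially on $\Omega$, the induced descent datum on $\Omega_{F_n}$ is the standard one. On the target of $\pi_{\GH}$ it is twisted by the cocycle $\sigma\mapsto b^{\pm1}\in\mathrm{PGL}_n(F)$. The corresponding Brauer class is that of the cyclic algebra $(F_n/F,\varpi^{\pm1})$, which has order $n$. This proves (i) and (ii).

Let $W$ be the image of the middle map of (\ref{eq:four}). The pullbacks of the two tangent bundles along $\pi_{\HT}$ and $\pi_{\GH}$ are $\mathcal{H}om(L(1),W)$ and $\mathcal{H}om(W,L)$ respectively. This gives (\ref{eq:tangent}) on $\calM_\infty$. The isomorphism is functorial in the sequence (\ref{eq:four}). It is therefore compatible with $G$, $D^\times$ and $\sigma$, and it descends to $\calM$.
\end{proof}

\subsubsection{The sheaves attached to representations}
The sheaves $\calF_\pi$ and $\calF_\tau$ of the introduction are obtained by descending constant sheaves along the torsors of Theorem \ref{thm:towers}. They are overconvergent. So is $j_!\calF_\tau$, since $\Omega$ is stable under specialization in $\bbP^d$. If $\varpi$ acts trivially on $\pi$ and $\tau$, then both sheaves come from \'etale sheaves on the $v$-stack
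\[
[\Omega/\bar G]=[\calM/(\bar G\times\bar D^\times)]=[X/\bar D^\times]
\]
over $F$. We can always reduce to this case.

\begin{lemma}\label{lem:centre}
There is an exact functor $\tau\mapsto\tau'$ from smooth representations of $D^\times$ to smooth representations of $\bar D^\times$, with natural isomorphisms $\tau'\cong\tau^{\oplus n}$ of modules and $\calF_{\tau'}\cong\calF_\tau^{\oplus n}$ of sheaves on $\Omega_{\bbC_p}$. The same holds for $G$ and $\bbP^d_{\bbC_p}$.
\end{lemma}

\begin{proof}
Let $H$ be $D^\times$ or $G$, and let $H^0$ be the subgroup on which the reduced norm is a unit. Over $\bbC_p$ the line bundle $\calI\otimes\det\calE$ is trivial, so $\det\alpha$ defines a map $\calM_{\infty,\bbC_p}\to\underline{F^\times}$. The preimage of $\calO_F^\times$ reduces the $H$-torsor of Theorem \ref{thm:towers} to $H^0$. Thus, over $\bbC_p$, the sheaf attached to a representation depends only on its restriction to $H^0$.

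Extend $\tau|_{H^0}$ to $\varpi^\bbZ\times H^0$ by letting $\varpi$ act trivially, and induce to $H$ to obtain $\tau'$. The restriction of $\tau'$ to $H^0$ is a sum of $n$ conjugates of $\tau|_{H^0}$. Each of them is naturally isomorphic to $\tau|_{H^0}$, because $\tau$ is a representation of $H$.
\end{proof}

\subsection{A retraction formula}\label{sec:retraction}
We treat the two directions of the correspondence together.

\begin{definition}\label{def:datum}
A \emph{test datum} $(S,\widetilde S,H,P,u)$ consists of
\begin{itemize}
\item a smooth proper $F$-scheme $S$, and a pro-\'etale torsor $\widetilde S\to S$ of diamonds under a $p$-adic Lie group $H$;
\item a Brauer--Severi variety $P$ of dimension $d$ over $F$, and a continuous homomorphism $H\to\Aut(P)(F)$;
\item an $H$-equivariant map $u:\widetilde S\to P$ over $F$.
\end{itemize}
We write $\bar u:S\to[P/H]$ for the induced map. The bundle $u^*T_P$ descends to a $v$-vector bundle $\bar u^*T_P$ on $S$. The \emph{Euler class} of the datum is its top Chern class (see \S\ref{sec:chern}),
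\[
e:=c_d(\bar u^*T_P)\in H^{2d}(S,\Lambda(d)).
\]
\end{definition}

Given a test datum, put
\[
Y:=(\widetilde S\times_FP)/H,\qquad q:Y\to S .
\]
Pro-\'etale locally on $S$, the map $q$ is the projection $S\times P\to S$. Hence $Y$ is a spatial diamond \cite[Proposition 13.4]{ECD}. The graph of $u$ defines a section $s:S\to Y$, which is a closed immersion.

\begin{proposition}\label{prop:retraction}
Let $\calK$ be a bounded complex of \'etale $\Lambda$-sheaves on $[P/H]$, with pullback $\calG$ to $Y$. Suppose that $\bar u^*\calK$ is identified with the constant complex attached to a bounded complex $A$ of $\Lambda$-modules.
\begin{enumerate}[(1)]
\item There is a map $\gamma:A\to R\Gamma(Y,\calG(d))[2d]$ whose composite with restriction along $s$ is the cup product
\[
e\cup-:A\to R\Gamma(S,A(d))[2d].
\]
\item Let $\lambda:H^{2d}(S,\Lambda(d))\to\Lambda$ be a linear form. Then multiplication by $\lambda(e)$ on $A$ factors through $R\Gamma(Y,\calG(d))[2d]$ in the derived category of $\Lambda$-modules.
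\end{enumerate}
All the maps are natural in $(\calK,A)$.
\end{proposition}

\begin{proof}
(1) Let $\mathbf H=\Aut(P)$. By \S\ref{sec:chern}, the diagonal of $P\times P$ has a cycle class in the cohomology with supports of $[(P\times P)/\mathbf H]^\diamond$, and its restriction to the diagonal is $c_d(T_P)$. The map $u\times\mathrm{id}$ induces
\[
Y\to[(P\times P)/\mathbf H]^\diamond,
\]
and the preimage of the diagonal is $s(S)$. By pullback we get a class $\cl\in H^{2d}_{s(S)}(Y,\Lambda(d))$ which restricts to $e$ on $S$.

The pullback of $s$ to a geometric point $\Spa(C,C^+)$ of $Y$ is either empty or an isomorphism. So $s_*$ is exact, $s_*\Lambda$ is the quotient of $\Lambda$ by its extension by zero from $Y\setminus s(S)$, and $s_*\Lambda\otimes^L\calG=s_*s^*\calG=s_*A$. In particular $\cl$ is a morphism $s_*\Lambda\to\Lambda(d)[2d]$. Tensoring it with $\calG$ gives the first arrow of
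\[
s_*A\to\calG(d)[2d]\to s_*A(d)[2d],
\]
and the second arrow is the unit of adjunction. Applying $s^*$ to the composite gives $e\otimes\mathrm{id}_A$. Now apply $R\Gamma(Y,-)$ and precompose with $A\to R\Gamma(S,A)$.

(2) The scheme $S$ has finite cohomological dimension, so the projection formula gives
\[
R\Gamma(S,A(d))=R\Gamma(S,\Lambda(d))\otimes^L_\Lambda A.
\]
The ring $\Lambda$ is self-injective, so $\lambda$ comes from a morphism $R\Gamma(S,\Lambda(d))[2d]\to\Lambda$. Tensor this morphism with $A$ and compose with the maps of (1).
\end{proof}

No purity theorem for $\calG$ was needed: we only used the existence of the Gysin map. For a point $x$ of the adic space $S$, let $C_x$ be a completed algebraic closure of its residue field.

\begin{corollary}\label{cor:retraction}
In the situation of Proposition \ref{prop:retraction}, assume that the terms of $\calK$ are overconvergent.
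\begin{enumerate}[(1)]
\item If $R\Gamma(P_{C_x},\calK)=0$ for all $x\in S$, then $\lambda(e)$ kills the cohomology of $A$.
\item Suppose that $\calK$ and $A$ sit in degree $0$. Let $t$ be an endomorphism of $(\calK,A)$ which kills $H^i(P_{C_x},\calK)$ for all $x\in S$ and $0\le i\le 2d$. Then $\lambda(e)\,t^{2d+1}=0$ on $A$.
\end{enumerate}
\end{corollary}

\begin{proof}
The torsor $\widetilde S$ is trivial over a geometric point of $S$. By Lemma \ref{lem:stalk}, the stalk of $Rq_*\calG$ at $x$ is thus $R\Gamma(P_{C_x},\calK)$, naturally in $\calK$. In case (1) we get $Rq_*\calG=0$, hence $R\Gamma(Y,\calG(d))=0$.

In case (2), $t$ kills the sheaves $R^iq_*\calG$ for $i\le 2d$. The Leray filtration of $H^{2d}(Y,\calG(d))$ has $2d+1$ graded pieces, which are subquotients of the groups $H^{2d-i}(S,R^iq_*\calG(d))$. So $t^{2d+1}$ kills $H^{2d}(Y,\calG(d))$. In both cases Proposition \ref{prop:retraction}(2) concludes the proof.
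\end{proof}

\subsection{The first Chern class of the Tate twist}\label{sec:kappa}
For $K/\bbQ_p$ finite, the classes $c_1(\widehat\calO(1))\in H^2(\Spd K,\mu_{p^m})$ form an element $\kappa\in H^2(K,\bbZ_p(1))$. It is compatible with extension of $K$.

\begin{proposition}\label{prop:kappa}
We have $\inv_K(\kappa)\in[K:\bbQ_p]\cdot\bbZ_p^\times$.
\end{proposition}

\begin{proof}
Restriction from $\bbQ_p$ to $K$ multiplies invariants by $[K:\bbQ_p]$. So it suffices to take $K=\bbQ_p$ and to show that $\kappa$ is non-zero in $H^2(\bbQ_p,\mu_p)$. Up to sign, this class is the image of the cyclotomic character $\chi$, viewed as a continuous cocycle with values in $\bbC_p^\times$, under the boundary map of
\[
1\to\mu_p\to\bbC_p^\times\to\bbC_p^\times\to1.
\]

Put $a=1+p$ if $p$ is odd and $a=5$ if $p=2$. Write $\chi=\epsilon\cdot a^{\ell}$, where $\epsilon$ has finite order and $\ell:\Gal(\overline{\bbQ}_p/\bbQ_p)\to\bbZ_p$ is a continuous homomorphism. By Hilbert's Theorem 90, $\epsilon$ is a coboundary in $\overline{\bbQ}_p^\times$, so we may discard it. Fix $v$ with $v^p=a$, and write $\ell(g)=r(g)+p\,w(g)$ with $r(g)\in\{0,\dots,p-1\}$ and $w(g)\in\bbZ_p$. The continuous cochain $c(g)=v^{r(g)}a^{w(g)}$ satisfies $c^p=a^\ell$. Since
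\[
r(g)+r(g')-r(gg')=-p\bigl(w(g)+w(g')-w(gg')\bigr),
\]
its coboundary is
\[
\frac{c(g)\cdot g(c(g'))}{c(gg')}=\Bigl(\frac{g(v)}{v}\Bigr)^{r(g')}.
\]
This is the cup product of the Kummer class of $a$ with $\ell\bmod p$. By local class field theory \cite[XIV, \S1]{Ser}, its invariant is $\pm\ell(\mathrm{rec}(a))\bmod p$. As $\chi(\mathrm{rec}(a))=a^{\pm1}$, the invariant is $\pm1$.
\end{proof}

\subsection{The Euler class on the Brauer--Severi variety}\label{sec:euler}
By Proposition \ref{prop:descent}, we have the test datum
\begin{equation}\label{eq:datum}
(S,\widetilde S,H,P,u)=(X,\calM,\bar G,\bbP^d_F,\pi_{\HT}).
\end{equation}
For a class in $H^{2d}(X,\bbZ_p(d))$ or $H^{2d}(X,\Lambda(d))$, we write $\deg$ for the degree of its restriction to $X_{\overline F}\cong\bbP^d_{\overline F}$.

\begin{proposition}\label{prop:euler}
The Euler class of (\ref{eq:datum}) is
\[
e=(-1)^d\bigl(c_d(T_X)+\kappa\,c_{d-1}(T_X)\bigr).
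\]
It satisfies $\deg(e)=(-1)^dn$, and there is a linear form $\lambda:H^{2d}(X,\Lambda(d))\to\Lambda$ with $\lambda(e)=\nu$.
\end{proposition}

\begin{proof}
By (\ref{eq:tangent}), $\bar u^*T_P$ is dual to $T_X\otimes\widehat\calO(1)$. The formula for $e$ follows from (\ref{eq:chern}), since $\kappa^2\in H^4(F,\bbZ_p(2))=0$. Let $\xi$ be the hyperplane class on $X_{\overline F}$. The total Chern class of the tangent bundle there is $(1+\xi)^n$, and $\kappa$ restricts to zero. Hence $\deg(e)=(-1)^dn$. If $p\nmid n$ or $\nu=2$, then $n\in\nu\bbZ_p^\times$, and we take for $\lambda$ a unit multiple of $\deg$.

Assume from now on that $p\mid n$ and $\nu=1$. We compute with $\bbZ_p$-coefficients; the cohomology groups of $X$ with finite coefficients are finite, so passing to the limit causes no difficulty. Since $F$ has cohomological dimension $2$, the Hochschild--Serre spectral sequence gives an exact sequence
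\[
0\to H^2(F,\bbZ_p(1))\to H^2(X,\bbZ_p(1))\to\bbZ_p\,\xi\to0 .
\]
Choose a lift $h$ of $\xi$, and write
\[
c_1(T_X)=nh+\beta,\qquad\beta\in H^2(F,\bbZ_p(1)).
\]

We claim that $\inv_F(\beta)$ is a unit. In the exact sequence
\[
0\to\Pic(X)\to\Pic(X_{\overline F})=\bbZ\to\mathrm{Br}(F),
\]
the generator maps to the class of $X$ \cite[\S5.4]{GS}, which has order $n$. So $\det T_X$, of degree $n$, generates $\Pic(X)$. By the Kummer sequence, $c_1(T_X)$ is non-zero in $H^2(X,\mu_p)$. As $p\mid n$, this class is the reduction of $\beta$, which proves the claim.

Let $\int:H^{2d+2}(X,\bbZ_p(d+1))\to\bbZ_p$ be the pushforward to $\Spec F$ followed by $\inv_F$. For $\eta\in H^2(F,\bbZ_p(1))$ and $\theta\in H^{2d}(X,\bbZ_p(d))$, the projection formula reads $\int\eta\,\theta=\inv_F(\eta)\deg(\theta)$. The product $c_d(T_X)c_1(T_X)$ comes from the Chow group $\mathrm{CH}^{d+1}(X)$, which is zero. Therefore
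\[
0=\int c_d(T_X)(nh+\beta)=n\int c_d(T_X)\,h+n\inv_F(\beta),
\]
and so $\int c_d(T_X)\,h=-\inv_F(\beta)$. Moreover $\deg(c_{d-1}(T_X)\,h)=\binom n2$. We obtain
\begin{equation}\label{eq:eh}
(-1)^d\int e\,h=-\inv_F(\beta)+\binom n2\inv_F(\kappa).
\end{equation}
If $p$ is odd or $4\mid n$, then $p$ divides $\binom n2$. In the remaining case $p=2$ and $[F:\bbQ_2]$ is even, so $p$ divides $\inv_F(\kappa)$ by Proposition \ref{prop:kappa}. Thus (\ref{eq:eh}) is a unit. The class $h$ and the map $\int$ are also defined modulo $p^m$, and we take for $\lambda$ a unit multiple of $\theta\mapsto\int\theta\,h$.
\end{proof}

\section{Applications to the $p$-adic Jacquet--Langlands correspondence}\label{sec:applications}

\subsection{Smooth representations of $D^\times$}

\begin{theorem}\label{thm:smooth}
Let $C$ be large.
\begin{enumerate}[(1)]
\item Let $\tau$ be a bounded complex of smooth representations of $D^\times$ on $\Lambda$-modules. If $\cJ_C(\tau)=0$, then $\nu$ kills the cohomology of $\tau$.
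\item Let $t$ be an endomorphism of a smooth representation $\tau$ of $D^\times$ on a $\Lambda$-module. If $t$ kills $H^i_c(\Omega_C,\calF_\tau)$ for $0\le i\le 2n-2$, then $\nu\,t^{2n-1}=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:centre} we may assume that $\varpi$ acts trivially. Consider the test datum (\ref{eq:datum}) and the overconvergent complex $\calK=j_!\calF_\tau$ on $[\bbP^d/\bar G]$. The map $\bar u$ factors as
\[
X\to[X/\bar D^\times]=[\Omega/\bar G]\subset[\bbP^d/\bar G].
\]
On $[X/\bar D^\times]$, the sheaf $\calF_\tau$ is attached to the tautological $\bar D^\times$-torsor, which is canonically trivial over $X$. So $\bar u^*\calK$ is constant with value $\tau$, naturally in $\tau$.

The spaces $X$ and $\bbP^d_F$ become isomorphic over $F_n$. Since $C$ is large, each field $C_x$ with $x\in X$ therefore embeds into $C$ over $F$. By Lemma \ref{lem:injective}, the maps
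\[
H^i(\bbP^d_{C_x},\calK)\to H^i(\bbP^d_C,\calK)=H^i_c(\Omega_C,\calF_\tau)
\]
are injective. Hence the hypotheses of Corollary \ref{cor:retraction} hold. Apply it with the linear form of Proposition \ref{prop:euler}.
\end{proof}

With coefficients in $\calO^+/p$, the large field is no longer needed.

\begin{theorem}\label{thm:Oplus}
Assume $\nu=1$. Let $\tau$ be a bounded complex of smooth mod $p$ representations of $D^\times$. If all cohomology groups of $\cJ^+(\tau)$ are almost zero, then $\tau$ is acyclic.
\end{theorem}

\begin{proof}
Choose a large field $C$. By Lemma \ref{lem:basechange}, the groups $H^i(\bbP^d_C,j_!\calF_\tau\otimes\calO^+/p)$ are almost zero. By Lemma \ref{lem:AS}, $\cJ_C(\tau)=0$. Now use Theorem \ref{thm:smooth}(1).
\end{proof}

\subsection{Banach representations of $D^\times$}
The passage to characteristic zero rests on the fact that our bounds are independent of $m$.

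\begin{lemma}\label{lem:bounded}
Let $\Phi$ be one of $\J$, $\cJ_C$ and $\cJ^+$, and let $B$ be a unitary Banach representation with $\Phi(B)=0$. There is an integer $c$ such that $p^c$ kills $H^i\Phi(B^\circ/p^m)$ for all $m$ and all $i\le 2d$.
\end{lemma}

\begin{proof}
Put $K=R\varprojlim_k\Phi(B^\circ/p^k)$. Its cohomology groups vanish in negative degrees. They are derived $p$-complete, and by assumption they are $p$-power torsion. Such a group is killed by a power of $p$ \cite{Bha}. Applying $\Phi$ to the sequences
\[
0\to B^\circ/p^k\xrightarrow{p^m}B^\circ/p^{k+m}\to B^\circ/p^m\to0
\]
and taking the limit over $k$ gives a triangle $K\xrightarrow{p^m}K\to\Phi(B^\circ/p^m)$. So $H^i\Phi(B^\circ/p^m)$ is an extension of a subgroup of $H^{i+1}(K)$ by a quotient of $H^i(K)$.
\end{proof}

\begin{theorem}\label{thm:banach}
Let $B$ be a non-zero unitary Banach representation of $D^\times$. Then $\cJ^+(B)\ne0$, and $\cJ_C(B)\neq0$ for every large $C$.
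\end{theorem}

\begin{proof}
The module $B^\circ/p^m$ is non-zero and free over $\bbZ/p^m$. So no non-zero integer kills it for all $m$.

Suppose that $\cJ_C(B)=0$, and take $c$ as in Lemma \ref{lem:bounded}. Theorem \ref{thm:smooth}(2) with $t=p^c$ shows that $\nu p^{c(2n-1)}$ kills every $B^\circ/p^m$, a contradiction.

Suppose that $\cJ^+(B)=0$, and again take $c$ as in Lemma \ref{lem:bounded}. Fix $m$ and put $\tau=(B^\circ/p^m)'$, in the notation of Lemma \ref{lem:centre}. Let $\calG$ be the sheaf on $Y$ attached to (\ref{eq:datum}) and $\calK=j_!\calF_\tau$. Base change to $\bbC_p$, and put $\calG^+=\calG\otimes_{\bbZ_p}\calO^+$. By Lemmas \ref{lem:stalk}(1) and \ref{lem:basechange}, the stalk of $R^iq_*\calG^+$ at a geometric point $\Spa(C,C^+)$ of $X_{\bbC_p}$ is almost isomorphic to $H^i\cJ^+(\tau)\otimes_{\calO_{\bbC_p}}C^+$. For $i\le 2d$ it is thus killed by $p^{c+1}$. By the Leray spectral sequence, $H^{2d}(Y_{\bbC_p},\calG^+(d))$ is killed by $p^{c'}$, where $c'=(c+1)(2d+1)$.

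Let $a\in\tau$. Map the class $\gamma(a)$ of Proposition \ref{prop:retraction}(1) to $H^{2d}(Y_{\bbC_p},\calG^+(d))$, and restrict it along $s$. We find that $p^{c'}$ kills the image of $e\cup a$ in $H^{2d}(X_{\bbC_p},\tau\otimes\calO^+(d))$. By the primitive comparison theorem \cite[Theorem 5.1]{Sch13}, this group is almost isomorphic to
\[
H^{2d}(X_{\bbC_p},\tau(d))\otimes_{\bbZ_p}\calO_{\bbC_p}=\tau\otimes_{\bbZ_p}\calO_{\bbC_p}.
\]
Here $e\cup a$ corresponds to $\deg(e)\,a=\pm na$. Hence $np^{c'+1}a=0$. So $np^{c'+1}$ kills every $B^\circ/p^m$, which is again a contradiction.
\end{proof}

\subsection{Scholze's functor for $\GL_2(F)$}

\begin{theorem}\label{thm:GL2}
Let $n=2$.
\begin{enumerate}[(1)]
\item Let $\pi$ be a bounded complex of smooth representations of $G$ on $\Lambda$-modules. If $\J(\pi)=0$, then $[F:\bbQ_p]$ kills the cohomology of $\pi$.
\item Let $t$ be an endomorphism of a smooth representation $\pi$ of $G$ on a $\Lambda$-module. If $t$ kills $H^i\J(\pi)$ for $i=0,1,2$, then $[F:\bbQ_p]\,t^3=0$.
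\item If $B$ is a non-zero unitary Banach representation of $G$, then $\J(B)\ne0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1) and (2), Lemma \ref{lem:centre} allows us to assume that $\varpi$ acts trivially. Choose a finite extension $F'\ne F$ of degree prime to $p$. An element of $F'\setminus F$ gives a point $y:\Spd F'\to\Omega$. Let $\calM_y$ be the fibre of $\pi_{\HT}$ over $y$, and consider the test datum
\[
(S,\widetilde S,H,P,u)=(\Spec F',\calM_y,\bar D^\times,X,\pi_{\GH}),
\]
with $\calK=\calF_\pi$. The map $\bar u$ is the composite
\[
\Spd F'\xrightarrow{y}\Omega\to[\Omega/\bar G]=[X/\bar D^\times].
\]
So $\bar u^*\calK$ is constant with value $\pi$, naturally in $\pi$.

By (\ref{eq:tangent}), $\bar u^*T_X\cong(y^*T_\Omega)^\vee\otimes\widehat\calO(-1)$. The line bundle $y^*T_\Omega$ comes from a one-dimensional $F'$-vector space, so it is trivial. Hence $e=-\kappa\in H^2(F',\Lambda(1))$. By Proposition \ref{prop:kappa}, a unit multiple $\lambda$ of the invariant map satisfies $\lambda(e)=[F:\bbQ_p]$. The space $S$ has a single point $x$, with $C_x\cong\bbC_p$, and $R\Gamma(X_{\bbC_p},\calK)=\J(\pi)$. So (1) and (2) follow from Corollary \ref{cor:retraction}.

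If $\J(B)=0$, take $c$ as in Lemma \ref{lem:bounded}. By (2), the integer $[F:\bbQ_p]\,p^{3c}$ kills $B^\circ/p^m$ for all $m$. This forces $B=0$, which proves (3).
\end{proof}

\appendix

\section{Sheaves of $p$-power torsion on diamonds}\label{sec:appendix}
We use two general results, both valid for arbitrary coefficients. An \'etale sheaf on a locally spatial diamond has the same \'etale, quasi-pro-\'etale and $v$-cohomology \cite[Propositions 14.7 and 14.8]{ECD}. The \'etale cohomology of a cofiltered limit of spatial diamonds is the colimit of their cohomologies \cite[Proposition 14.9]{ECD}.

\subsection{Characteristic classes}\label{sec:chern}
The functor $Z\mapsto Z^\diamond$ sends a finite type $F$-scheme to the diamond of its analytification. It preserves finite limits and takes \'etale covers to $v$-covers. It therefore defines a morphism from the $v$-topos of $\Spd F$ to the big \'etale topos of finite type $F$-schemes. For a smooth linear algebraic group $\mathbf H$, the pullback of the stack $[Z/\mathbf H]$ is
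\[
[Z/\mathbf H]^\diamond:=[Z^\diamond/\mathbf H^\diamond].
\]
Thus classes in the cohomology of $[Z/\mathbf H]$ with coefficients in $\Lambda(i)$, with or without supports in a closed substack, pull back to $[Z/\mathbf H]^\diamond$. This is functorial and respects cup products. We use it in two cases.

A $v$-vector bundle $V$ of rank $r$ is a map to $(B\GL_r)^\diamond$. We define $c_i(V)$ as the pullback of the universal \'etale Chern class. For an algebraic bundle this is the usual class, and for a line bundle it is given by the Kummer sequence. The identities
\begin{equation}\label{eq:chern}
c_r(V^\vee)=(-1)^rc_r(V),\qquad c_r(V\otimes L)=\sum_{i=0}^rc_{r-i}(V)\,c_1(L)^i,
\end{equation}
with $L$ a line bundle, hold on $B\GL_r\times B\mathbb G_m$. Hence they hold for all $v$-vector bundles.

Let $P$ be a Brauer--Severi variety of dimension $d$ and $\mathbf H=\Aut(P)$. The diagonal $\Delta$ has a cycle class in $H^{2d}_{[\Delta/\mathbf H]}([(P\times P)/\mathbf H],\Lambda(d))$, whose restriction to $[\Delta/\mathbf H]$ is $c_d(T_P)$. Indeed, in any bounded range of degrees these cohomology groups are computed by smooth varieties $(P\times P\times U)/\mathbf H$, for $U$ a suitable open subset of a representation of $\mathbf H$. On them the assertion is the self-intersection formula \cite[VII, \S4]{SGA5}.

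\subsection{Stalks and change of base field}

\begin{lemma}\label{lem:stalk}
\begin{enumerate}[(1)]
\item Let $q:Y\to S$ be a map from a spatial diamond to a quasi-compact separated rigid space, and let $\calG$ be a bounded complex of \'etale sheaves on $Y$. The stalk of $Rq_*\calG$ at a geometric point $\bar x=\Spa(C_x,C_x^+)$ is $R\Gamma(Y\times_S\bar x,\calG)$.
\item Let $P$ be a proper $F$-scheme and $\calK$ a bounded complex of overconvergent sheaves on its diamond. For $C$ complete and algebraically closed, $R\Gamma(P_{(C,C^+)},\calK)=R\Gamma(P_{(C,\calO_C)},\calK)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The point $\bar x$ is the limit of its quasi-compact separated \'etale neighbourhoods. Apply \cite[Proposition 14.9]{ECD} to their preimages in $Y$.

(2) Let $w:P_{(C,\calO_C)}\to P_{(C,C^+)}$ be the inclusion. Its pullback to a geometric point $\Spa(L,L^+)$ is $\Spa(L,L'^+)$, for a valuation ring $L'^+\supset L^+$. This space is non-empty, connected and has no higher \'etale cohomology. As $\calK$ is overconvergent, the argument of (1) shows that $\calK\to Rw_*w^*\calK$ is an isomorphism on stalks.
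\end{proof}

\begin{lemma}\label{lem:injective}
Let $C_1\subset C_2$ be complete algebraically closed extensions of $F$. Let $Z$ be a proper rigid space over $C_1$ and $\calK$ a bounded complex of \'etale sheaves on $Z$. Then $H^i(Z,\calK)\to H^i(Z_{C_2},\calK)$ is injective.
\end{lemma}

\begin{proof}
The affinoid $C_1$-algebras $R$ with a continuous homomorphism $R\to C_2$ form a filtered category, and $\varinjlim R^\circ=\calO_{C_2}$. Hence $\Spd C_2=\varprojlim\Spd R$. By \cite[Proposition 14.9]{ECD}, a class that vanishes on $Z_{C_2}$ vanishes on $Z\times_{C_1}\Spa R$ for some $R$. The algebra $R$ is non-zero, so it has a $C_1$-point. Restricting to this point shows that the class is zero.
\end{proof}

\subsection{Coefficients in $\calO^+$}

\begin{lemma}\label{lem:basechange}
Let $\tau$ be a bounded complex of smooth representations of $D^\times$ on $\Lambda$-modules, and let $\Spa(C,C^+)$ be a geometric point over $\bbC_p$. The natural map
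\[
H^i\cJ^+(\tau)\otimes_{\calO_{\bbC_p}}C^+\to H^i(\bbP^d_{(C,C^+)},j_!\calF_\tau\otimes_{\bbZ_p}\calO^+)
\]
is an almost isomorphism for all $i$.
\end{lemma}

\begin{proof}
The ring $C^+$ is flat over $\calO_{\bbC_p}$, so we may assume that $\tau$ sits in one degree. By the proof of Lemma \ref{lem:centre}, $\calF_\tau$ is the filtered colimit of the finite local systems attached to the finite $\calO_D^\times$-stable submodules of $\tau$. Both sides commute with filtered colimits. We may thus replace $\calF_\tau$ by a finite local system $\calL$.

Let $U_k\subset\bbP^d$ be the locus where $|l(z)|\ge|\varpi|^k\max_i|z_i|$ for all primitive linear forms $l$ over $\calO_F$. Let $W_k$ be the locus where all these inequalities are strict. Finitely many $l$ suffice in both cases. So $W_k$ is closed, while $U_k$, $U_k\setminus W_k$ and $\bbP^d\setminus W_k$ are quasi-compact open. Moreover $\bigcup_kW_k=\Omega$. For a sheaf $\calK$ on $\Omega$, it follows from \cite[Proposition 14.9]{ECD} that $\varinjlim_kR\Gamma(\bbP^d\setminus W_k,j_!\calK)=0$. By excision,
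\[
R\Gamma(\bbP^d,j_!\calK)=\varinjlim_k\ \mathrm{fib}\bigl(R\Gamma(U_k,\calK)\to R\Gamma(U_k\setminus W_k,\calK)\bigr).
\]
This holds over $\bbC_p$ and over $(C,C^+)$.

It remains to prove almost base change for $R\Gamma(V,\calL\otimes\calO^+)$, with $V\subset\Omega_{\bbC_p}$ quasi-compact open. Choose a pro-\'etale hypercover of $V$ by affinoid perfectoid spaces on which $\calL$ is constant. On such a space $\Spa(R,R^+)$, the cohomology of $\calO^+/p^r$ is almost $R^+/p^r$, in degree $0$ \cite[Lemma 4.10]{Sch13}. The base change to $(C,C^+)$ is again affinoid perfectoid, and there the cohomology is almost $R^+/p^r\otimes_{\calO_{\bbC_p}}C^+$. The lemma follows by descent.
\end{proof}

\begin{lemma}\label{lem:AS}
Let $\calK$ be a bounded complex of \'etale $\bbF_p$-sheaves on $\bbP^d_C$. If $H^i(\bbP^d_C,\calK\otimes\calO^+/p)$ is almost zero for all $i$, then $R\Gamma(\bbP^d_C,\calK)=0$.
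\end{lemma}

\begin{proof}
We use the Artin--Schreier sequence on the pro-\'etale site, as in \cite[\S5]{Sch13}. Let $\calO^{\flat+}\subset\calO^\flat$ be the tilted structure sheaves. Let $\mathfrak m$ be the maximal ideal of $\calO_{C^\flat}$, and choose $z\in\mathfrak m$ with $|z|=|p|$, so that $\calO^{\flat+}/z=\calO^+/p$. The sheaf $\calO^\flat/\calO^{\flat+}$ is a filtered colimit of successive extensions of $\calO^+/p$. So the cohomology of $\calK\otimes\calO^\flat/\calO^{\flat+}$ is killed by $\mathfrak m$.

Now put
\[
\calN:=\calO^\flat/\mathfrak m\calO^{\flat+}=\varinjlim_k\calO^\flat/z^{1/p^k}\calO^{\flat+}.
\]
This is a colimit of copies of $\calO^\flat/\calO^{\flat+}$ along multiplications by elements of $\mathfrak m$. Hence $R\Gamma(\bbP^d_C,\calK\otimes\calN)=0$. The map $x\mapsto x^p-x$ is surjective on $\calO^\flat$ with kernel $\bbF_p$, and by completeness it is bijective on $\mathfrak m\calO^{\flat+}$. We obtain an exact sequence
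\[
0\to\bbF_p\to\calN\to\calN\to0.
\]
Tensoring it with $\calK$ and taking cohomology gives the lemma.
\end{proof}

\end{document}
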